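\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\phi}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The threshold for monotonicity of volume]
{The $C^2$ threshold for monotonicity of volume
with respect to boundary distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
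We show that volume is monotone with respect to boundary distances
in a $C^2$ neighborhood of every simple Riemannian or Finsler metric on $D^n$.
For Finsler metrics with the Holmes--Thompson volume and $n\ge3$, this is optimal.
Monotonicity fails in every $C^{1,\alpha}$ neighborhood, $\alpha<1$,
of every simple metric, even for pairs of simple metrics.
Moreover, no Finsler metric of dimension at least three is a minimal filling.
As an application, we give a negative answer to a question of Busemann:
flat discs in normed spaces need not minimize the Holmes--Thompson area.
\end{abstract}

\maketitle

\section{Introduction}

Let $D=D^n$ be the closed unit ball in $\R^n$, $n\ge2$.
A Riemannian or Finsler metric $\phi$ on $D$ is \textit{simple}
if $\pd D$ is strictly convex and every geodesic is a shortest path
free of conjugate points. We write $d_\phi$ for the distance in $(D,\phi)$
and $bd_\phi$ for its restriction to $\pd D\times\pd D$.

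By Santal\'o's formula, the volume of a simple metric can be recovered
from $bd_\phi$. One would like to know whether larger boundary distances
force a larger volume. For Riemannian metrics this is predicted by the
minimal filling conjecture of Burago and Ivanov \cite{BI10,I10}.
The conjecture is known for flat domains \cite{Gr}, for domains in negatively
curved symmetric spaces \cite{BCG}, for almost flat and almost hyperbolic metrics
\cite{BI10,BI13}, and for thin neighborhoods of submanifolds \cite{HSS}.
For Finsler metrics with the Holmes--Thompson volume, the same question
is raised in \cite[\S4]{I10} and \cite{K}.
The answer is affirmative for metrics on $D^2$, see \cite{I11}.

For arbitrary simple metrics in higher dimensions, the known results are local.
After the work of Croke, Dairbekov and Sharafutdinov \cite{CDS},
which requires a curvature bound, Ivanov \cite{I13} proved monotonicity
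in a $C^\infty$ neighborhood of any simple Riemannian or Finsler metric.
Koehler \cite{K} proved it for pairs of simple reversible metrics
whose boundary distance functions are close in the strong $C^2$ topology
off the diagonal. This condition forces the two metrics to agree on $\pd D$.

In this paper we find out how far Ivanov's theorem extends in the Finsler category.
Our first result replaces $C^\infty$ by $C^2$. It applies in particular to Riemannian metrics.

\begin{theorem}\label{t-pos}
Every simple Finsler metric $\phi_0$ on $D^n$ has a $C^2$ neighborhood $\U$
with the following property. If $\phi,\phi'\in\U$ and $bd_{\phi'}\ge bd_\phi$, then
$$
 \vol(D^n,\phi')\ge\vol(D^n,\phi),
$$
with equality only if $bd_{\phi'}=bd_\phi$.
\end{theorem}

The main result is that for $n\ge3$ no weaker H\"older topology will do,
whatever the metric $\phi_0$. In particular, the global statement is false.

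\begin{theorem}\label{t-neg}
Let $n\ge3$ and $0<\alpha<1$. Let $\phi_0$ be a simple Finsler metric on $D^n$
and $\U$ a $C^{1,\alpha}$ neighborhood of $\phi_0$.
Then there are Finsler metrics $\phi,\phi'\in\U$, equal to $\phi_0$ near $\pd D$, such that
$$
 bd_{\phi'}\ge bd_\phi \qquad\text{and}\qquad \vol(D^n,\phi')<\vol(D^n,\phi).
$$
They can be chosen to satisfy either one of the following conditions:

{\rm(A)} $\phi=\phi_0$;

{\rm(B)} both $\phi$ and $\phi'$ are simple.

\noindent
If $\phi_0$ is reversible, then $\phi$ and $\phi'$ can be chosen reversible.
\end{theorem}

Our conventions are the usual ones. A \textit{Finsler metric} is a function
$\phi$ on the tangent bundle which is positively homogeneous,
and smooth and positive off the zero section,
with $\phi^2$ having positive definite Hessian on the fibers there.
It is \textit{reversible} if $\phi(-v)=\phi(v)$.
Metrics on $D$ are topologized as functions on $D\times S^{n-1}$.
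The \textit{Holmes--Thompson volume} $\vol$ is the symplectic volume of the
co-ball bundle $\{\phi^*\le1\}$ divided by $\omega_n$.
Here $\phi^*$ is the dual norm and $\omega_n$ is the volume of the Euclidean unit ball.

The plan of the proof of Theorem \ref{t-neg} is as follows.
Near one geodesic, a Finsler metric is described by a time-dependent
Hamiltonian on $\R^{2n-2}$ which is convex in the momenta.
Volume is governed by the average of the Hamiltonian, while lengths are governed by the Lagrangian.
Replace the Hamiltonian $k^2/2$ by the maximum of its tangent lines at the integers.
This lowers it by $1/24$ on average, and it raises the Lagrangian by
$$
 \beta(s)=\tfrac12\{s\}(1-\{s\}),
$$
where $\{s\}$ is the fractional part of the velocity $s$.
With one degree of freedom, a trajectory can adjust its velocity so that there is no net gain.
With two degrees of freedom, we couple four such modifications
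so that the four velocities are in effect linear functions of only two variables.
With suitable phases, every trajectory is then lengthened by almost $11/64$,
which exceeds the total cost $4/24$.
It remains to localize this periodic model and implant it along a geodesic of $\phi_0$.

\begin{remark}
The proof of Theorem \ref{t-pos} uses Koehler's formula for the difference of volumes \cite{K}.
The new ingredient is a uniform estimate near the diagonal.
Playing the actions of orbits against the average of a Hamiltonian (the Calabi invariant)
is the method of Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS}.
Abbondandolo, Benedetti and Edtmair \cite{ABE} found a similar
dichotomy between $C^2$ and $C^1$ for contact forms near Zoll ones.
Those constructions do not have to preserve convexity, which is the main constraint here.
Our model is also reminiscent of the counterexamples of \v Sver\'ak \cite{Sv}
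and of Haim-Kislev and Ostrover \cite{HKO}, but it uses neither.
Lemma \ref{l-change} is a variant of the perturbations preserving boundary distances
from \cite{I13,BI16}.
\end{remark}

\begin{remark}
The Riemannian minimal filling conjecture is not settled here.
The metric $\phi'$ in Theorem \ref{t-neg} is not Riemannian, and by \cite{Gr} it cannot be
when $\phi$ is Euclidean. We also do not know whether (A) and (B) can be achieved together.
\end{remark}

Busemann \cite{Bu} asked whether flat $n$-discs in normed spaces minimize
the Holmes--Thompson area among surfaces with the same boundary; see also \cite[\S4]{I10}.
This is true in codimension one. Burago and Ivanov \cite{BI02} proved it for $n=2$
when the competitors are discs, and showed that it fails for chains with rational coefficients.
For $n\ge3$ it fails already for discs, even in the Euclidean case singled out in \cite{I10}.

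\begin{cor}\label{c-bus}
For every $n\ge3$ there is a finite-dimensional normed space $V$
with an $n$-dimensional Euclidean subspace whose unit ball $D$ has the following property.
Some Lipschitz map $D\to V$, equal to the identity on $\pd D$,
has smaller Holmes--Thompson area than $D$.
\end{cor}

Part (A) of Theorem \ref{t-neg} can be applied in a small ball of any Finsler manifold.
Hence no Finsler manifold of dimension $n\ge3$ is a minimal filling.
For closed manifolds we obtain the following.

\begin{cor}\label{c-sys}
Let $(M,\phi)$ be a closed Finsler manifold of dimension $n\ge3$.
Arbitrarily $C^1$-close to $\phi$ there is a Finsler metric $\phi'$, reversible if $\phi$ is,
which has smaller volume and for which the minimal length in every
free homotopy class of loops is at least that for $\phi$.
\end{cor}

Thus no smooth Finsler metric in dimension $n\ge3$, for instance the round
metric on $\mathbb{RP}^n$, maximizes the Holmes--Thompson systolic ratio.
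Taking a flat torus for $(M,\phi)$, we get a reversible Finsler $n$-torus whose volume is
less than that of the flat metric defined by its stable norm.
So the volume growth conjecture of \cite{BI02} is false for $n\ge3$.

Theorem \ref{t-pos} is proved in section \ref{sec-pos}, with a technical lemma
deferred to Appendix \ref{app}. The proof of Theorem \ref{t-neg} takes up
sections \ref{sec-ham}--\ref{sec-proof}, and the corollaries are deduced in section \ref{sec-cor}.
Throughout the paper $m=n-1$.

\section{Proof of Theorem \ref{t-pos}}
\label{sec-pos}

We use a standard criterion: a metric on $D$ with strictly convex boundary
is simple if all maximal geodesics have finite length and no conjugate points.
Indeed, the exponential map at an interior point is then a covering of $D$,
so geodesics from that point are determined by their endpoints.

Let $\Gamma$ be the complement of the diagonal in $\pd D\times\pd D$.
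For a smooth function $f(x,y)$ on $\Gamma$, put $\Omega_f=d(d_yf)=-d(d_xf)$.
Suppose that $f=bd_\phi$ with $\phi$ simple. Then $-d_xf$ is the restriction to $T_x\pd D$
of the initial unit co-vector of the geodesic from $x$ to $y$.
Hence $\Omega_f$ is the symplectic form of the space of geodesics.
We orient $\Gamma$ by $\Omega_f^m$, and Santal\'o's formula reads
\begin{equation}\label{e-santalo}
 \vol(D,\phi)=\frac1{n!\,\omega_n}\int_\Gamma f\,\Omega_f^m .
\end{equation}

\begin{lemma}\label{l-diag}
A simple metric $\phi_0$ has a $C^2$ neighborhood $\U$, consisting of simple metrics,
with the following property. Let $\phi,\phi'\in\U$, $f=bd_\phi$ and $f'=bd_{\phi'}$.
Then $|\Omega_f|\le C/|x-y|$ for some constant $C$, and
$$
 \tfrac12\,\Omega_f^m\le\big((1-s)\Omega_f+s\Omega_{f'}\big)^m\le2\,\Omega_f^m
 \qquad\text{on $\Gamma$, for all $s\in[0,1]$}.
$$
\end{lemma}

The lemma is proved in Appendix \ref{app}. Put $h=f'-f$, $\Omega=\Omega_f$, $\Omega'=\Omega_{f'}$ and
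$$
 \Sigma=\sum_{k=0}^{m-1}\Omega^k\wedge(\Omega')^{m-1-k}.
$$
The form $\Sigma$ is closed and has degree $m-1$ in each of $x$ and $y$. Therefore
$$
 d\big((f\,d_yh+h\,d_xf)\wedge\Sigma\big)=(f\,\Omega_h-h\,\Omega)\wedge\Sigma .
$$
Since $(\Omega')^m-\Omega^m=\Omega_h\wedge\Sigma$, we obtain Koehler's identity
$$
 f'(\Omega')^m-f\Omega^m
 =h\sum_{k=0}^m\Omega^k\wedge(\Omega')^{m-k}+d\big((f\,d_yh+h\,d_xf)\wedge\Sigma\big).
$$
The sum on the right equals $n\int_0^1((1-s)\Omega+s\Omega')^m\,ds$.

Integrate the identity over $\{|x-y|\ge r\}$.
The boundary of this set has area $O(r^{m-1})$. On the boundary, $f$ and $h$ are $O(r)$,
their differentials are bounded, and $\Sigma=O(r^{1-m})$.
Hence the boundary term in Stokes' theorem is $O(r)$.
If $h\ge0$, then letting $r\to0$ and using \eqref{e-santalo} and the lemma gives
$$
 \vol(D,\phi')-\vol(D,\phi)\ge\frac1{2\,m!\,\omega_n}\int_\Gamma h\,\Omega^m .
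$$
Theorem \ref{t-pos} follows.

\section{Model Hamiltonians}
\label{sec-ham}

We consider smooth Hamiltonians $H(t,X,P)$, where $t\in[0,1]$ and $X,P\in\R^m$.
All of them are quadratic in $P$ up to a term which is bounded together with
its derivatives in $(X,P)$. The \textit{action} of a trajectory is $\int P\,dX-H\,dt$.

We call $H$ \textit{convex} if $\pd_P^2H\ge cI$ for a constant $c>0$.
In this case let $L$ be the corresponding Lagrangian,
and let $f_H(X_0,X_1)$ be the minimum of $\int_0^1L\,dt$ over paths from $X_0$ to $X_1$.
By Tonelli's theorem, this is the least action of a trajectory with these endpoints.

We call $H$ \textit{twisting} if the \textit{endpoint map}
$(X(0),P(0))\mapsto(X(0),X(1))$ is a local diffeomorphism.
In a continuous family of convex twisting Hamiltonians,
the Morse index of the trajectory with given initial data cannot change.
So if one member of the family has no conjugate points, then none has.

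Fix $T,\tau>0$. A \textit{base curve} is a smooth path $S(t)$, $t\in[0,1]$,
of symmetric $m\times m$ matrices such that
$$
 \dot S>0,\qquad S(0)=-TI,\qquad S(1)=\tau I .
$$
Put $Q_S=\frac12\ip{\dot SP}{P}$. This Hamiltonian has no conjugate points.
A \textit{perturbation} is a smooth function $g_t(z)$ of $t\in[0,1]$ and $z=(x,p)\in\R^{2m}$
which is bounded with all derivatives and vanishes for $t$ near $0$ and $1$. Define
$$
 H_{S,g}(t,X,P)=Q_S(t,P)+g_t(X-S(t)P,P).
$$

The trajectories of $H_{S,g}$ are the curves $(X,P)=(x+Sp,p)$,
where $z(t)=(x(t),p(t))$ is a trajectory of the Hamiltonian $g$.
Write $z(0)=(x_0,p_0)$, $z(1)=(x_1,p_1)$, $\Delta x=x_1-x_0$ and $\Delta p=p_1-p_0$. Then
\begin{equation}\label{e-ends}
 X(0)=x_0-Tp_0,\qquad X(1)=x_1+\tau p_1 .
\end{equation}
The action equals $\int(p\,dx-g\,dt)+\frac T2|p_0|^2+\frac\tau2|p_1|^2$.
The trajectory of $Q_S$ with the same endpoints has action $|X(1)-X(0)|^2/(2T+2\tau)$.
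Subtracting, we find that the \textit{excess} of the former over the latter is
\begin{equation}\label{e-excess}
 \E=\A+\frac\tau2|\Delta p|^2-\frac{|\Delta x+\tau\Delta p|^2}{2(T+\tau)},
 \qquad\text{where}\quad
 \A=\int(p-p_0)\,dx-g\,dt .
\end{equation}
Neither \eqref{e-ends} nor \eqref{e-excess} involves $S$.
Thus being twisting is a property of $g$ alone.
Likewise, $f_{H_{S,g}}$ is the same for all $S$ that make $H_{S,g}$ convex, and we denote it by $f_g$.

\begin{lemma}\label{l-local}
For every base curve $S$ and every $C_0>0$ there is $r>0$ with the following property.
Let $H_{S,g}$ and $H_{S,g'}$ be convex, with $|\nabla_zg|,|\nabla_zg'|\le C_0$.
Suppose that $g_t\le g'_t$ for all $t$ on the ball of radius $r$ about $z_*=(x_*,p_*)$.
Then $f_g\ge f_{g'}$ at the point $(x_*-Tp_*,\,x_*+\tau p_*)$.
\end{lemma}

\begin{proof}
Write $H,H'$ for the two Hamiltonians and $L,L'$ for their Lagrangians.
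Let $(X,P)$ be a minimizing trajectory of $H$ with the given endpoints.
The corresponding curve $z(t)$ has length at most $C_0$.
By \eqref{e-ends}, it stays within distance $O(C_0)$ of $z_*$.

Define $P'(t)$ by $\pd_PH'(t,X,P')=\dot X=\pd_PH(t,X,P)$.
Then $\dot S(P'-P)=O(C_0)$. So for a suitable $r$ the point $(X-SP',P')$ lies in the given ball, and
$$
 L'(t,X,\dot X)=\ip{P'}{\dot X}-H'(t,X,P')\le\ip{P'}{\dot X}-H(t,X,P')\le L(t,X,\dot X).
$$
It remains to integrate over $t$.
\end{proof}

The next lemma says that a compactly supported perturbation which is compatible
with one base curve can be realized over any other.

\begin{lemma}\label{l-change}
Let $S$ and $S'$ be base curves that coincide near $t=0$ and $t=1$.
Let $g$ be a compactly supported perturbation such that $H_{S',g}$ is convex.
Then there is a convex Hamiltonian $H$ such that

{\rm(i)} $H-Q_S$ has compact support in $(0,1)\times\R^{2m}$, and $\int(H-Q_S)=\int g$;

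{\rm(ii)} $f_H=f_g$;

{\rm(iii)} if $sg$ is twisting for all $s\in[0,1]$, then $H$ has no conjugate points.
\end{lemma}

\begin{proof}
Write $Z=(X,P)$. Let $\rho_0\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.
For large $R_0$ and small $\ep>0$, put
$$
 \rho(Z)=\rho_0\big(\ep\log(|Z|/R_0)\big),\qquad
 K_t(Z)=\tfrac12\rho(Z)\ip{(S'(t)-S(t))P}{P}.
$$
For fixed $t$, let $\Theta_t^s$ be the flow of the autonomous Hamiltonian $K_t$, and let $\Theta_t=\Theta_t^1$.
Then $\Theta_t$ is a compactly supported loop of symplectomorphisms, equal to the identity for $t$ near $0$ and $1$.
If $\Phi_t$ is the flow of $Q_S$, then $\Theta_t\circ\Phi_t$ is the flow of
$$
 \tilde H=Q_S\circ\Theta_t^{-1}+\int_0^1(\pd_tK_t)\circ\Theta_t^{-s}\,ds .
$$
All these maps preserve volume, so
$$
 \int(\tilde H-Q_S)=\int(K_1-K_0)\,dZ=0 .
$$
The Hamiltonians $\tilde H$, $Q_S$ and $Q_{S'}$ have the same time-one map.
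They also have the same action as a function of the initial point.
Indeed, the differential of this function is determined by the time-one map,
and the three functions agree far from the origin.

If $\rho$ is replaced by a constant $c\in[0,1]$, the formula for $\tilde H$ gives
$(1-c)Q_S+cQ_{S'}$. These Hamiltonians are convex uniformly in $c$.
We compare $\tilde H$ with them by scaling.
The flows $\Theta_t^s$, $|s|\le1$, change $|Z|$ by a factor of at most $C$,
where $C$ does not depend on $R_0$ or on $\ep\le1$.
The construction commutes with the rescaling $K\mapsto\lambda^{-2}K(\lambda\,\cdot)$,
which preserves Hessians. On the annulus $\{(2C)^{-1}\le|Z|\le2C\}$, the function $\rho(\lambda Z)$
is $O(\ep)$-close to a constant in $C^4$, uniformly in $\lambda$.
Hence at every point the Hessian of $\tilde H$ is $O(\ep)$-close to that of some
$(1-c)Q_S+cQ_{S'}$. So $\tilde H$ is convex for small $\ep$.
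The same holds with $s\rho$ in place of $\rho$, for $s\in[0,1]$.
This gives a family of convex twisting Hamiltonians joining $Q_S$ to $\tilde H$.

We have $\tilde H=Q_{S'}$ for $|Z|<R_0/C$.
Let $\mathcal T$ be the union of the trajectories of $Q_{S'}$ for which $z$ lies in a fixed
closed ball containing the supports of all $g_t$.
Choose $R_0$ so large that $\tilde H=Q_{S'}$ near $\mathcal T$, and define
$$
 H=\tilde H+g_t(X-S'P,P).
$$
The set $\mathcal T$ is invariant for $H$, $\tilde H$, $H_{S',g}$ and $Q_{S'}$.
Near $\mathcal T$ we have $H=H_{S',g}$. Outside $\mathcal T$ we have $H=\tilde H$ and $H_{S',g}=Q_{S'}$.
Thus $H$ is convex and has the same time-one map and the same actions as $H_{S',g}$.
This proves (ii), and (i) is clear.
For (iii), continue the above family from $\tilde H$ to $H$ by using $sg$ in place of $g$.
All its members are convex and twisting.
\end{proof}

\section{Four shears}
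\label{sec-shears}

From now on $m\ge2$. The construction rests on the following numerical fact.

\begin{lemma}\label{l-numbers}
There is a smooth $1$-periodic function $\psi$ with $\psi''>-1$ and $\int_0^1\psi>0$
such that the function
$$
 b(s)=\max_{k\in\R}\big(-\tfrac12(s-k)^2-\psi(k)\big)
$$
satisfies
$$
 b(\xi)+b(\xi+\eta+\tfrac12)+b(\eta)+b(\xi-\eta+\tfrac14)>0\qquad\text{for all $\xi,\eta\in\R$}.
$$
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_4$ denote the four arguments, and consider $\sum\beta(s_j)$,
where $\beta(s)=\frac12\{s\}(1-\{s\})$.
The lines $s_j\in\Z$ cut the plane into convex polygons, and the sum is concave on each of them.
So its minimum is attained at a point where two of the $s_j$ are integers.
Modulo $\Z^2$, these points and the values of the sum are as follows.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
 \text{integers} & s_1,s_3 & s_1,s_2 & s_2,s_3 & s_1,s_4 & s_3,s_4 & s_2,s_4\\ \hline
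 (\xi,\eta) & (0,0) & (0,\frac12) & (\frac12,0) & (0,\frac14) & (\frac34,0) & (\frac18,\frac38),\ (\frac58,\frac78)\\
 \sum\beta(s_j) & \frac{14}{64} & \frac{14}{64} & \frac{14}{64} & \frac{12}{64} & \frac{12}{64} & \frac{11}{64}
\end{array}
$$
Hence $\sum\beta(s_j)\ge\frac{11}{64}$.

Choose $\mu$ with $\frac1{24}<\mu<\frac{11}{256}$, and first take $\psi(k)=\mu-\frac12\dist(k,\Z)^2$.
Its mean value is $\mu-\frac1{24}>0$.
Testing the maximum with $k=\lfloor s\rfloor+\frac12$ gives $b\ge\beta-\mu$,
so $\sum b(s_j)\ge\frac{11}{64}-4\mu>0$.
Both inequalities survive uniformly small changes of $\psi$.
We have $\psi''\ge-1$ in the sense of distributions.
So it suffices to mollify $\psi$ and multiply it by a number slightly less than~$1$.
\end{proof}

Let $\psi_j$ and $b_j$, $j=1,\dots,4$, be the functions $\psi(\cdot+\kappa_j)$ and $b(\cdot+\kappa_j)$,
where $(\kappa_j)=(0,\frac12,0,\frac14)$.
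Since $\psi''>-1$, the maximum defining $b_j$ is attained at the unique critical point. That is,
\begin{equation}\label{e-legendre}
 b_j\big(k+\psi_j'(k)\big)=-\tfrac12\psi_j'(k)^2-\psi_j(k).
\end{equation}
In the first two coordinates of $\R^m$, define
$$
 a_1=(1,0),\quad a_2=(1,1),\quad a_3=(0,1),\quad a_4=(1,-1),\qquad
 \Lambda=\begin{pmatrix}-1&1\\-2&1\end{pmatrix},
$$
and extend these by zeros. The vectors $c_j=\Lambda a_j$ are $(-1,-2)$, $(0,-1)$, $(1,1)$ and $(-2,-3)$.
They satisfy
\begin{equation}\label{e-products}
\begin{aligned}
 \ip{c_1}{a_1}=\ip{c_2}{a_2}&=-1, &\qquad \ip{c_2}{a_1}&=0,\\
 \ip{c_4}{a_4}=\ip{c_3}{a_3}&=1, & \ip{c_3}{a_4}&=0 .
\end{aligned}
\end{equation}
For $w\in\R^m$, put
$$
 B^+(w)=b_1(\ip{a_1}{w})+b_2(\ip{a_2}{w}),\qquad
 B^-(w)=-b_3(\ip{a_3}{w})-b_4(\ip{a_4}{w}).
$$
These functions are Lipschitz. By Lemma \ref{l-numbers} and periodicity,
\begin{equation}\label{e-gap}
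 B^+-B^-\ge\beta_0\qquad\text{for a constant $\beta_0>0$}.
\end{equation}

Define linear functions on the phase space by
$$
 k_j(z)=\ip{a_j}{x-\Lambda^Tp}=\ip{a_j}{x}-\ip{c_j}{p}.
$$
By the \textit{step} $\pm j$ we mean the perturbation $\pm\dot s_j(t)\,\psi_j(k_j(z))$,
where $s_j(t)$ is a smooth nondecreasing function going from $0$ to $1$
within a given subinterval of $(\frac14,\frac34)$.
Its flow preserves $k_j$ and moves $(x,p)$ along a segment by the vector $\mp\psi_j'(k_j)\,(c_j,a_j)$.
We consider three perturbations, each made of consecutive steps with disjoint time intervals:
$$
 g^+\colon\ +1,\,+2;\qquad\quad g^-\colon\ -4,\,-3;\qquad\quad g^\circ\colon\ +1,\,+2,\,+3,\,+4 .
$$

\begin{lemma}\label{l-two}
Along every trajectory of $g^\pm$ we have $\A=B^\pm(x_1-\Lambda^Tp_0)$.
The Jacobian determinant of the map $z(0)\mapsto(p_0,x_1)$ for the perturbation $sg^\pm$
is bounded away from zero, uniformly in $s\in[0,1]$.
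\end{lemma}

\begin{proof}
Let $(i,j,\sigma)$ be $(1,2,1)$ for $g^+$ and $(4,3,-1)$ for $g^-$.
By \eqref{e-products}, $\ip{c_i}{a_i}=\ip{c_j}{a_j}=-\sigma$ and $\ip{c_j}{a_i}=0$.
Let $k$ be the value of $k_i$ during the first step, and $k'$ the value of $k_j$ during the second.
Put $v=\psi_i'(k)$ and $v'=\psi_j'(k')$. Then
$$
 k=k_i(z(0)),\qquad k'=k_j(z(0))-\sigma v\ip{c_i}{a_j},\qquad x_1=x_0-\sigma(vc_i+v'c_j).
$$
It follows that $w=x_1-\Lambda^Tp_0$ satisfies
\begin{equation}\label{e-w}
 \ip{a_i}{w}=k+v,\qquad \ip{a_j}{w}=k'+v' .
\end{equation}
The integral of $(p-p_0)\,dx$ over the two segments is
$$
 \tfrac12v^2\ip{a_i}{c_i}+\ip{va_i+\tfrac12v'a_j}{v'c_j}=-\tfrac\sigma2(v^2+v'^2).
$$
Also, $\int g^\pm\,dt=\sigma(\psi_i(k)+\psi_j(k'))$.
The first assertion now follows from \eqref{e-legendre} and \eqref{e-w}.

Fix $p_0$. By \eqref{e-w}, the map $x_0\mapsto x_1$ is triangular in the coordinates
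$\ip{a_i}{\cdot}$, $\ip{a_j}{\cdot}$, and it fixes the remaining $m-2$ coordinates.
Its Jacobian determinant is $(1+\psi_i''(k))(1+\psi_j''(k'))$.
The same computation applies to $s\psi$, which gives the second assertion.
\end{proof}

The two parts of Theorem \ref{t-neg} correspond to the following choices:
$$
\begin{aligned}
 &\text{(A)}\qquad g^0=0, &\quad g^1&=g^\circ, &\quad \tau&=T;\\
 &\text{(B)}\qquad g^0=g^-, & g^1&=g^+, & \tau&=1/T .
\end{aligned}
$$
In both cases
\begin{equation}\label{e-mean}
 \int_0^1(g_t^1-g_t^0)\,dt=\sum_{j=1}^4\psi_j\circ k_j .
\end{equation}

\begin{prop}\label{p-periodic}
If $T$ is sufficiently large, then the following holds in each of the cases {\rm(A)} and {\rm(B)}.

{\rm(i)} For every base curve $S$ there are base curves $S^0,S^1$, equal to $S$ near $t=0$ and $t=1$,
such that $H_{S^0,g^0}$ and $H_{S^1,g^1}$ are convex.

{\rm(ii)} $f_{g^1}\ge f_{g^0}$.

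{\rm(iii)} In case {\rm(B)}, the Jacobian determinants of the endpoint maps of $sg^0$ and $sg^1$
are bounded away from zero, uniformly in $s\in[0,1]$.
\end{prop}

\begin{proof}
(i) For the zero perturbation take $S$ itself.
For each of the other three we construct a suitable curve $S'$. During the step $\pm j$,
\begin{equation}\label{e-hess}
 \pd_P^2H_{S',g}=\dot S'\pm\dot s_j\,\psi_j''\;dd^T,\qquad d=c_j+S'a_j .
\end{equation}
We first find a nondecreasing curve $S_*$ for which this is nonnegative.

Choose $0<\theta'<\theta<1$ with $\psi''\ge-\theta'$.
Let $q(s)=\theta s/(1-\theta s)$, so that $q'=\theta(1+q)^2$. For $g^\circ$, put
$$
 S_*=-q(1-s_1)\,c_1c_1^T-q(1-s_2)\,c_2c_2^T+q(s_3)\,c_3c_3^T+q(s_4)\,c_4c_4^T .
$$
For $g^+$, use only the first two terms.
By \eqref{e-products}, during the step $+j$ the vector $d_*=c_j+S_*a_j$ equals $(1+q)c_j$,
where $q$ is evaluated as in the $j$th term. Hence
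$$
 \dot S_*=\theta\,\dot s_j\,d_*d_*^T .
$$
For $g^-$, put $S_*=-c_3c_3^T-(1-s_0)\,c_4c_4^T$,
where $s_0(t)$ increases from $0$ to $1$ between the two steps.
By \eqref{e-products}, $d_*=0$ during both steps.

Now let $S'=S_*+\ep(t-1)I$ on $[\frac14,\frac34]$, so that $d=d_*+O(\ep)$.
For a positive step, $\theta\,d_*d_*^T-\theta'dd^T\ge-C\ep^2I$ because $\theta'<\theta$.
For a negative step, $dd^T=O(\ep^2)$.
So the matrix \eqref{e-hess} is at least $(\ep-C'\ep^2)I$, and between the steps $\dot S'\ge\ep I$.
Fix a small $\ep$.

If $T$ is large, then $S'(\frac14)>-TI$ and $S'(\frac34)<\tau I$.
(In case (B) the second inequality holds because $S_*\le0$.)
Hence $S'$ extends to a base curve which equals $S$ near $0$ and $1$.

(ii) The constants below do not depend on $T$.
Note that the trajectories of $g^\pm$ and $g^\circ$ have uniformly bounded length.

Consider case (A). Take a trajectory of $g^\circ$, and let $(\bar x,\bar p)$ be its position after two steps.
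Its first half is a trajectory of $g^+$.
Its second half, traversed backwards, is a trajectory of $g^-$ from $(x_1,p_1)$ to $(\bar x,\bar p)$.
By Lemma \ref{l-two} and \eqref{e-gap},
$$
 \A=B^+(\bar x-\Lambda^Tp_0)-B^-(\bar x-\Lambda^Tp_1)+\ip{\Delta p}{x_1-\bar x}
 \ge\beta_0-C|\Delta p| .
$$
Since $c_j=\Lambda a_j$, we have $\Delta x=\Lambda\Delta p$. So \eqref{e-excess} with $\tau=T$ gives
$$
 \E=\A+\frac T4|\Delta p|^2-\frac12\ip{\Delta x}{\Delta p}-\frac{|\Delta x|^2}{4T}
 \ge\beta_0-C|\Delta p|+\Big(\frac T4-C\Big)|\Delta p|^2 .
$$
For large $T$ this is positive for every trajectory, which proves (ii) in case (A).

In case (B), formula \eqref{e-excess} gives $\E=\A+O(1/T)$.
Let $z$ and $z'$ be trajectories of $g^+$ and $g^-$ with the same endpoints \eqref{e-ends}. Then
$$
 p_0-p_0'=(x_0-x_0')/T,\qquad x_1-x_1'=-(p_1-p_1')/T .
$$
The differences $z(1)-z(0)$ and $z'(1)-z'(0)$ are bounded.
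It follows that $x_0-x_0'=O(1)$, and then that $p_0-p_0'$ and $x_1-x_1'$ are $O(1/T)$.
By Lemma \ref{l-two} and \eqref{e-gap}, the action of the first trajectory exceeds that of the second
by at least $\beta_0-O(1/T)$, which is positive for large $T$.

(iii) Up to an invertible linear change of the target, the endpoint map is
$z(0)\mapsto(p_0-x_0/T,\ x_1+p_1/T)$.
Its derivative is uniformly $O(1/T)$-close to that of the map in Lemma \ref{l-two}.
\end{proof}

\section{Proof of Theorem \ref{t-neg}}
\label{sec-proof}

We treat (A) and (B) together. Fix $T$, $\tau$, $g^0$ and $g^1$ as in Proposition \ref{p-periodic}.

\medskip\textit{Step 1: the metric near a geodesic.}
Extend $\phi_0$ to a simple metric on a slightly larger disc,
and let $u$ be the distance from a point outside $D$.
Then $u$ is smooth on $D$, $\phi_0^*(du)=1$, and the gradient curves of $u$ are geodesics.
Choose one that meets the interior of $D$. It is transverse to $\pd D$ at both ends.
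Near it, introduce coordinates $(t,X)$, with $t\in[0,1]$ and $X$ near $0\in\R^m$,
such that the gradient curves are the $t$-lines, traversed with $t$ increasing,
and $\pd D$ is given by $t\in\{0,1\}$.

Write co-vectors as $du+E\,dt+P\,dX$. Near $du$, the unit co-ball is given by
$$
 E+\HH(t,X,P)\le0,
$$
where $\pd_P^2\HH>0$, and both $\HH$ and $\pd_P\HH$ vanish at $P=0$.
The geodesics whose unit co-vectors lie in this region, parametrized by $t$, are the trajectories of $\HH$.
The length of such a geodesic is the increment of $u$ plus the action.

As $\delta\to0$, the functions $\delta^{-2}\HH(t,\delta X,\delta P)$ converge,
with all derivatives on compact sets, to a positive definite quadratic form in $P$ depending on $t$.
After a linear change of $X$, the integral of this form over $[0,1]$ is $\frac12(T+\tau)|P|^2$.
Then the limit is $Q:=Q_S$ for a base curve $S$.

\medskip\textit{Step 2: cutting off the periodic model.}
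We construct convex Hamiltonians $H^i=Q+G^i$, $i=0,1$,
where the $G^i$ have compact support in $(0,1)\times\R^{2m}$, such that
\begin{equation}\label{e-model}
 f_{H^1}\ge f_{H^0}\qquad\text{and}\qquad\int(G^1-G^0)>0 .
\end{equation}
In case (A) we will have $G^0=0$. In case (B) neither Hamiltonian will have conjugate points.

Let $S^0,S^1$ be as in Proposition \ref{p-periodic}(i).
Choose a smooth function $\lambda(t)$ with compact support in $(0,1)$ such that $|g_t^0|,|g_t^1|\le\lambda(t)/2$.
Choose compactly supported smooth functions $\chi,\nu\colon\R^{2m}\to[0,1]$ such that
$\nu=1$ near the closure of $\{0<\chi<1\}$ and
$$
 4\int_0^1\psi\cdot\int\chi>\int_0^1\lambda\cdot\int\nu .
$$
For example, let $\chi$ drop from $1$ to $0$ in a thin spherical shell,
and let $\nu$ be supported in a slightly thicker one. For large $R$, define
$$
 \tilde g^0_t(z)=\chi(z/R)\,g^0_t(z),\qquad
 \tilde g^1_t(z)=\chi(z/R)\,g^1_t(z)-\lambda(t)\,\nu(z/R).
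$$
By \eqref{e-mean} and the Riemann--Lebesgue lemma, $\int(\tilde g^1-\tilde g^0)>0$ for large $R$.

On any ball of fixed radius, $\tilde g^i$ is $O(1/R)$-close in $C^2$ to $cg^i$ plus a function of $t$,
for some constant $c\in[0,1]$. Hence $H_{S^i,\tilde g^i}$ is convex for large $R$.
Trajectories stay in balls of bounded radius, so in case (B) Proposition \ref{p-periodic}(iii) shows that
$s\tilde g^i$ is twisting for all $s\in[0,1]$.

We claim that $f_{\tilde g^1}\ge f_{\tilde g^0}$.
Let $r$ be given by Lemma \ref{l-local} for both $S^0$ and $S^1$. It does not depend on $R$.
Fix a pair of endpoints and let $\mathcal B$ be the ball of radius $r$ about the corresponding point $z_*$.
There are three possibilities, and in each of them we apply Lemma \ref{l-local}.

If $\chi(\cdot/R)=1$ on $\mathcal B$, then $\tilde g^1\le g^1$ and $\tilde g^0=g^0$ there.
Hence $f_{\tilde g^1}\ge f_{g^1}\ge f_{g^0}\ge f_{\tilde g^0}$ at the given endpoints.

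If $\chi(\cdot/R)=0$ on $\mathcal B$, then $\tilde g^1\le0=\tilde g^0$ there.
We compare both perturbations with $0$.

Otherwise $\nu(\cdot/R)=1$ on $\mathcal B$, provided that $R$ is large.
Then $\tilde g^1\le-\lambda/2\le\tilde g^0$ there, and we compare both with the perturbation $-\lambda(t)/2$.

The claim follows. Now Lemma \ref{l-change}, applied to $S'=S^i$ and $g=\tilde g^i$,
gives the required $H^i$. In case (A) we simply take $H^0=Q$.

\medskip\textit{Step 3: from Hamiltonians to metrics.}
Let $G$ be a smooth function with compact support in $(0,1)\times\R^{2m}$ such that $Q+G$ is convex.
Modify the co-ball bundle of $\phi_0$ by replacing $\HH$ with
$$
 \HH(t,X,P)+\delta^2G(t,X/\delta,P/\delta).
$$
If $\phi_0$ is reversible, make the symmetric modification near $-du$ as well.
For small $\delta$, the new function has positive definite Hessian in $P$, uniformly in $\delta$.
So we obtain a Finsler metric $\phi_\delta[G]$. It equals $\phi_0$ near $\pd D$, and it is reversible if $\phi_0$ is.
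Increasing $G$ decreases the metric, and
\begin{equation}\label{e-volume}
 \vol(D,\phi_\delta[G])=\vol(D,\phi_0)-\frac{\kappa\,\delta^{2m+2}}{\omega_n}\int G,
\end{equation}
where $\kappa=2$ in the reversible case and $\kappa=1$ otherwise.

As $\delta\to0$, the dual norms converge to $\phi_0^*$ in $C^0$,
and they stay bounded in $C^2$ and uniformly convex.
By Legendre duality, the metrics $\phi_\delta[G]$ converge to $\phi_0$ in $C^0$ and stay bounded in $C^2$.
By interpolation, they converge in $C^{1,\alpha}$.

Let $\K\subset(0,1)\times\R^{2m}$ be compact. We say that a maximal geodesic of $\phi_\delta[G]$
\textit{visits} $\K$ if one of its unit co-vectors lies in the region of Step 1
and satisfies $(t,X/\delta,P/\delta)\in\K$.
In the reversible case we allow the geodesic to be reversed first.
In the rescaled variables $(X/\delta,P/\delta)$, such a geodesic is a trajectory of the Hamiltonian
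$\delta^{-2}\HH(t,\delta\,\cdot)+G$, which converges to $Q+G$.
So for small $\delta$ it runs from $t=0$ to $t=1$.
Its rescaling, action and linearized flow are uniformly close to those of a trajectory of $Q+G$ meeting $\K$.

A geodesic that does not visit the support of $G$ is a geodesic of $\phi_0$.
Absence of conjugate points is an open condition on a compact family of trajectories.
By the criterion in section \ref{sec-pos}, we conclude that
if $Q+G$ has no conjugate points, then $\phi_\delta[G]$ is simple for small $\delta$.

\medskip\textit{Step 4: comparison of distances.}
Let $\K\subset(0,1)\times\R^{2m}$ be a compact set containing the supports of $G^0$ and $G^1$.
Put $W=\lambda(t)\,\nu_1(X,P)$, where $\nu_1\ge0$ is smooth, compactly supported,
and equal to $1$ near all trajectories of $H^1$ that meet $\K$.

Fix $\ep>0$ so small that $H^0-\ep W$ and $H^1-\ep W$ are convex,
$\int(G^1-\ep W-G^0)>0$, and, in case (B), $H^1-\ep W$ has no conjugate points.
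The trajectories of $H^1-\ep W$ that meet $\K$ are those of $H^1$,
with the action increased by $\ep_1=\ep\int\lambda>0$. Define
$$
 \phi=\phi_\delta[G^0],\qquad \phi'=\phi_\delta[G^1-\ep W],\qquad \phi''=\phi_\delta[G^0-\ep W].
$$
By Step 3, for small $\delta$ the metrics $\phi$ and $\phi'$ lie in $\U$ and satisfy (A) or (B), respectively.
By \eqref{e-volume}, $\vol(D,\phi')<\vol(D,\phi)$. Note also that $\phi''\ge\phi$.

It remains to show that $d_{\phi'}(y_0,y_1)\ge d_\phi(y_0,y_1)$ for distinct $y_0,y_1\in\pd D$.
Let $\gamma$ be a $\phi'$-shortest path from $y_0$ to $y_1$.
Since $\pd D$ is strictly convex, $\gamma$ is a maximal geodesic.

Suppose that $\gamma$ does not visit $\K$.
Then the co-spheres of $\phi'$ and $\phi''$ coincide near its unit co-vectors.
Hence its $\phi'$-length equals its $\phi''$-length, which is at least $d_\phi(y_0,y_1)$.

Suppose that $\gamma$ visits $\K$. Reversing it if necessary (in the reversible case),
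we have $y_0=(0,\delta X_0)$ and $y_1=(1,\delta X_1)$, with $X_0,X_1$ bounded independently of $\delta$.
By Step 3,
$$
 d_{\phi'}(y_0,y_1)\ge u(y_1)-u(y_0)+\delta^2\big(f_{H^1}(X_0,X_1)+\ep_1-o(1)\big).
$$
On the other hand, let $X(t)$ be a minimizer for $H^0$ from $X_0$ to $X_1$.
The Lagrangians of the rescaled Hamiltonians converge uniformly on compact sets,
so the $\phi$-length of the path $(t,\delta X(t))$ gives
$$
 d_\phi(y_0,y_1)\le u(y_1)-u(y_0)+\delta^2\big(f_{H^0}(X_0,X_1)+o(1)\big).
$$
Both error terms are uniform in $\gamma$.
By \eqref{e-model}, $d_{\phi'}(y_0,y_1)>d_\phi(y_0,y_1)$ for small $\delta$.
Theorem \ref{t-neg} is proved.

\section{Flat discs and closed manifolds}
\label{sec-cor}

\begin{proof}[Proof of Corollary \ref{c-bus}]
Let $\phi_0$ be the Euclidean metric on $D$, and let $\phi'$ be a reversible metric
given by Theorem \ref{t-neg}(A). Fix $\ep>0$ with $(1+\ep)^n\vol(D,\phi')<\vol(D,\phi_0)$.
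Choose unit co-vectors $\ell_1,\dots,\ell_N$ such that the map $\ell=(\ell_i)\colon\R^n\to\R^N$
satisfies $|v|\le(1+\ep)\|\ell v\|_\infty$ for all $v$.

Let $V$ be $\R^N$ with the norm whose unit ball is the convex hull of $\ell(D)$
and the cube $\{\|\cdot\|_\infty\le(1+\ep)^{-1}\}$.
The intersection of this cube with $\ell(\R^n)$ lies in $\ell(D)$.
Hence $\ell$ embeds the Euclidean space $\R^n$ in $V$ isometrically.
Moreover, $\|\cdot\|_V\le(1+\ep)\|\cdot\|_\infty$.

Since $bd_{\phi'}\ge bd_{\phi_0}$, each function $\ell_i|_{\pd D}$ is $1$-Lipschitz for $d_{\phi'}$.
Extend it to a $1$-Lipschitz function on $(D,d_{\phi'})$.
Together these extensions form a $(1+\ep)$-Lipschitz map $(D,\phi')\to V$ which equals $\ell$ on $\pd D$.
Its area is at most $(1+\ep)^n\vol(D,\phi')$, which is less than the area $\vol(D,\phi_0)$ of $\ell(D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-sys}]
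A sufficiently small coordinate ball $D\subset M$ is simple,
because after rescaling its metric is $C^2$-close to a constant norm.
Modify the metric inside $D$ as in Theorem \ref{t-neg}(A), obtaining $\phi'$ of smaller volume.

A noncontractible loop of finite length is not contained in $D$.
Only finitely many of its arcs in $D$ meet the compact set where the metric was changed.
Replace each of these arcs by the $\phi$-geodesic in $D$ with the same endpoints.
The new loop is homotopic to the old one, and its $\phi$-length does not exceed
the $\phi'$-length of the old one.
\end{proof}

\appendix
\section{The estimate near the diagonal}
\label{app}

Here we prove Lemma \ref{l-diag}.
We extend all metrics slightly beyond $D$ by an extension operator which is continuous in $C^2$.
The map $\phi\mapsto\phi^*$ is continuous in $C^2$.
Hence the co-geodesic flow depends on $\phi\in C^2$ continuously in $C^1$.
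In the geodesic equation $\ddot\gamma=F_\phi(\gamma,\dot\gamma)$,
the function $F_\phi$ depends on $\phi\in C^2$ continuously in $C^0$.
So the conditions in the criterion of section \ref{sec-pos} are $C^2$-open,
and all metrics near $\phi_0$ are simple.

Consider any sequences $\phi,\phi'\to\phi_0$ in $C^2$ and $(x,y)\in\Gamma$; we suppress the index.
It suffices to show that, along a subsequence, $|x-y|\,|\Omega_f|$ is bounded at $(x,y)$ and
\begin{equation}\label{e-ratio}
 \big((1-s)\Omega_f+s\Omega_{f'}\big)^m\big/\,\Omega_f^m\to1\qquad\text{uniformly in $s\in[0,1]$}.
\end{equation}

Suppose first that $(x,y)$ converges to a point of $\Gamma$.
The limit geodesic is transverse to $\pd D$ and has no conjugate points.
Since the flows converge in $C^1$, both $\Omega_f$ and $\Omega_{f'}$ converge to the corresponding
nondegenerate form of $\phi_0$, and we are done.

So we may assume that $r=|x-y|\to0$, $x\to x_\infty$ and $e=(y-x)/r\to e_\infty$.
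Then $e_\infty\perp x_\infty$. Let $\Pi=e^\perp$.
The $\phi$-geodesic from $x$ to $y$ has length $O(r)$ and bounded acceleration.
Hence it can be written as
$$
 \gamma(t)=x+r(te+Z(t)),\qquad t\in[0,1],\quad Z(t)\in\Pi,\quad Z(0)=Z(1)=0,
$$
where $\dot Z\to0$ uniformly.

The length of a curve of this form, with arbitrary $Z(0)$ and $Z(1)$, is
$$
 r\int_0^1\phi\big(x+r(te+Z),\,e+\dot Z\big)\,dt .
$$
The integrand converges in $C^2$ to the Lagrangian $\phi_0(x_\infty,e_\infty+\dot Z)$,
which does not depend on $Z$. Hence the linearized Hamiltonian flows converge as well.
Let $N=-\pd_x\pd_yd_\phi(x,y)$, regarded as a bilinear form on $\R^n$.
Then $rN|_{\Pi\times\Pi}$ is the inverse of the derivative of $Z(1)$ with respect to the initial momentum.
Therefore
\begin{equation}\label{e-N}
 rN|_{\Pi\times\Pi}\to\pd_v^2\phi_0(x_\infty,e_\infty)|_{e_\infty^\perp\times e_\infty^\perp},
\end{equation}
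and the limit is positive definite. The form $N'$ defined by $\phi'$ has the same limit.

In our parametrization the geodesic equation reads
$\ddot Z=r\,(F-\ip Fe(e+\dot Z))$, where $F=F_\phi(\gamma,e+\dot Z)$.
So $\ddot Z/r$ converges uniformly to the component $Y$ of $F_{\phi_0}(x_\infty,e_\infty)$ orthogonal to $e_\infty$.
Since $Z(0)=Z(1)=0$, the tangent vectors $v_x=e+\dot Z(0)$ and $v_y=e+\dot Z(1)$ satisfy
$$
 v_x=e-\tfrac r2Y+o(r),\qquad v_y=e+\tfrac r2Y+o(r).
$$
The same holds for the vectors $v'_x,v'_y$ defined by $\phi'$.
Since $\ip xe=-r/2$ and $\ip ye=r/2$, we get
$$
 v_x'-v_x=o(r),\qquad \ip x{v_x}=-\tfrac r2\big(1+\ip{x_\infty}{Y}\big)+o(r),
$$
and similarly at $y$, with the opposite sign in the second formula.
The inequality $1+\ip{x_\infty}{Y}>0$ is precisely the strict convexity of $\pd D$
for $\phi_0$ in the direction $e_\infty$.

Let $\pi_x,\pi_x'\colon T_x\pd D\to\Pi$ be the projections along $v_x$ and $v_x'$.
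Define $\pi_y,\pi_y'$ likewise. These maps are bounded and invertible, and for $\zeta\in\Pi$,
$$
 \pi_x'\pi_x^{-1}\zeta=\zeta+\frac{\ip{\zeta}{x}}{\ip{v_x}{x}}\,(v_x'-v_x).
$$
Hence $\pi_x'\pi_x^{-1}\to I$, and in the same way $\pi_y'\pi_y^{-1}\to I$.

By the first variation formula, $N(v_x,\cdot)=0$ and $N(\cdot,v_y)=0$.
So $\Omega_f$ pairs $\xi\in T_x\pd D$ with $\eta\in T_y\pd D$ by $-N(\pi_x\xi,\pi_y\eta)$,
and $\Omega_{f'}$ pairs them by $-N'(\pi'_x\xi,\pi'_y\eta)$.
By \eqref{e-N}, $r|\Omega_f|$ is bounded.
Identify both tangent spaces with $\Pi$ by means of $\pi_x$ and $\pi_y$.
Under this identification, the matrices of the pairings $r\Omega_f$ and $r\Omega_{f'}$
converge to the same nondegenerate matrix.
The left-hand side of \eqref{e-ratio} is the determinant of a convex combination of these
two matrices divided by the determinant of the first, so it tends to $1$. \qed

\end{document}
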